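\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Exl}[Thm]{Example}
\newtheorem{Rmk}[Thm]{Remark}
\newtheorem{Question}[Thm]{Question}

\newcommand{\Zh}{\mathcal{Z}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\aut}{\mathrm{Aut}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Cu}{\mathrm{Cu}}
\newcommand{\rcp}{\mathrm{rcp}}
\newcommand{\hht}{\mathrm{ht}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\title{Rokhlin-type properties, finite entropy and $\Zh$-stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

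\begin{document}

\begin{abstract}
We show that finite topological entropy, in the sense of Voiculescu and Brown, forces a crossed product to be regular even when the algebra acted on is not. Let $\alpha$ be an automorphism of a unital separable exact $C^*$-algebra $A$ with no nontrivial invariant ideals. If $\alpha$ has finite entropy and finite Rokhlin dimension, with or without commuting towers, then $A\rtimes_\alpha\Z$ is pure, and it is $\Zh$-stable when $A$ is nuclear. The result extends to the generalized tracial Rokhlin property, to actions of amenable groups, and to inductive limits of actions of finite entropy. In that form it contains the theorem of Elliott and Niu on minimal homeomorphisms of mean dimension zero. The main tool is an operator-valued restricted isometry estimate, which takes the place of the small boundary property.
\end{abstract}

\maketitle

Absorption of the Jiang--Su algebra $\Zh$ is the regularity hypothesis under which simple nuclear $C^*$-algebras are classified. Its counterpart for the Cuntz semigroup is pureness (\cite{Winter}), which includes strict comparison and is also of interest for non-nuclear algebras. Every $\Zh$-stable algebra is pure (\cite{Rordam04}), and the converse has recently been proved for simple separable nuclear algebras (\cite{EHSSTW,OAI-TW}). A basic problem is to recognize these properties of a crossed product from the dynamics.

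For noncommutative coefficient algebras, most of the known results are permanence theorems: if $A$ is regular and the action has a Rokhlin-type property, then the crossed product is regular (\cite{HWZ,SWZ,HO}). The commutative theory shows that an action can also create regularity. The crossed product by a minimal homeomorphism of an infinite compact metric space $X$ is $\Zh$-stable if $X$ is finite dimensional (\cite{TW}), and more generally if the mean dimension is zero (\cite{EN}). It is not always $\Zh$-stable (\cite{GK}), and mean dimension zero is now known to be necessary (\cite{OAI-rc}). By a theorem of Lindenstrauss (\cite{Lin}), the minimal homeomorphisms of mean dimension zero are exactly the inverse limits of those of finite entropy. So in this setting $\Zh$-stability is governed by entropy. See \cite{Niu,Nar,GL} for actions of other groups on spaces.

Much less is known when the coefficient algebra is neither commutative nor regular. Hirshberg showed in \cite[Section 4]{Hir} that a Rokhlin automorphism has a $\Zh$-stable crossed product if it is nearly approximately inner, a condition modelled on odometers. Archey, Buck and Phillips treated classes of automorphisms of $C(X,D)$ in \cite{ABP}. The closest general result is due to Elliott, Li, Niu and Wang (\cite{ELNW}). Assuming a weak Rokhlin property and a comparison property for elements of $A$, they bound the radius of comparison of the crossed product by an invariant defined through comparison in $A$ along orbits. That invariant vanishes, for instance, when $A$ is stably finite and exact with finite radius of comparison.

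In this paper we prove that the entropy criterion holds for noncommutative algebras. Our main result is Theorem \ref{Thm:main}. Let a countably infinite amenable group act on a unital separable exact $C^*$-algebra $A$ with no nontrivial invariant ideals. Suppose that the action has Rokhlin towers in a weak sense, and that $A$ is locally approximated by invariant subalgebras on which the entropy is finite. Then the crossed product is pure, and it is $\Zh$-stable if $A$ is nuclear. Nothing is assumed about the dimension, traces, stable rank or Cuntz semigroup of $A$.

The commutative proofs cut the space along sets with small boundaries, and they use dimension theory to compare vector bundles. Neither tool is available here. We instead solve each comparison problem in the bidual, approximate the solution in $A$, and choose the approximations independently at random along a F{\o}lner set. Section \ref{sec:RIP} contains the estimate which shows that the resulting errors are small in the Cuntz semigroup. Section \ref{sec:entropy} applies it to actions of finite entropy. In Section \ref{sec:towers} we pass to the crossed product. Section \ref{sec:examples} verifies the tower hypothesis for the usual Rokhlin-type properties and discusses the need for each assumption.

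Several ideas come from earlier work. Haagerup and Thorbj{\o}rnsen (\cite{HT}) used random matrices and finite dimensional approximations to compare projections in exact $C^*$-algebras. Trace estimates which lose only the logarithm of the dimension are familiar from \cite{AW}. Restricted isometries were introduced by Cand\`es and Tao (\cite{CT}). The passage from towers to comparison in a crossed product follows the pattern of \cite{Niu,ELNW}.

We fix some notation and record the results we use. Throughout, $G$ is a countably infinite amenable group and $\alpha$ is an action of $G$ on a unital separable exact $C^*$-algebra $A$. We call $A$ \emph{$\alpha$-simple} if it has no nontrivial invariant closed ideals. We write $B=A\rtimes_\alpha G$, with canonical unitaries $u_g$ and conditional expectation $E\colon B\to A$. Ultrapowers are taken along a fixed free ultrafilter $\omega$.

A nonempty finite set $S\subset G$ is \emph{$(K,\eta)$-invariant} if $Kg\subseteq S$ for at least $(1-\eta)|S|$ elements $g\in S$. A statement holds for \emph{sufficiently invariant} $S$ if it holds for all $(K,\eta)$-invariant $S$, for some finite $K$ and some $\eta>0$. We use the Ornstein--Weiss theorem (\cite{OW}) in the following form. Given a F{\o}lner sequence $(F_n)$ and $\eta\in(0,1/2)$, there is a finite family $\cT$ of subsets of $G$ with these properties:
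\begin{itemize}
\item each $T\in\cT$ lies in some $F_n$ with $|T|\geq(1-\eta)|F_n|$;
\item every sufficiently invariant $S$ contains pairwise disjoint right translates of members of $\cT$ which cover at least $(1-\eta)|S|$ points.
\end{itemize}

We write $\precsim$ for Cuntz subequivalence, $[a]$ for the class of $a$ in the Cuntz semigroup, and $\ll$ for compact containment. For a real number $r\geq0$, the multiple $rx$ means $\lfloor r\rfloor x$. We use the standard facts from \cite{Rordam92} freely. In particular, if $a$ is self-adjoint, $b\geq 0$ and $a\leq b$, then $a_+\precsim b$.

Write $x<_s y$ if $(k+1)x\leq ky$ for some $k\geq 1$. A $C^*$-algebra has \emph{$m$-comparison} if $x\leq y_0+\cdots+y_m$ whenever $x<_sy_l$ for $l=0,\ldots,m$. It is \emph{$n$-almost divisible} if for all $x'\ll x$ and $N\geq1$ there is $y$ with $Ny\ll x$ and $x'\ll(N+1)(n+1)y$. It is \emph{pure} if both hold with $m=n=0$. We rely on the following two theorems.
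\begin{itemize}
\item A $C^*$-algebra which has $m$-comparison and is $n$-almost divisible, for some $m$ and $n$, is pure (\cite{APTV}).
\item A simple separable nuclear pure $C^*$-algebra is $\Zh$-stable (\cite{EHSSTW,OAI-TW}).
\end{itemize}

Finally, let $D\subseteq B(H)$ be a unital $C^*$-algebra, let $\Omega\subset D$ be finite and let $\kappa>0$. The \emph{completely positive rank} $\rcp(\Omega,\kappa)$ is the least $N$ for which there are completely positive contractions $\varphi\colon D\to M_N$ and $\psi\colon M_N\to B(H)$ with $\|\psi\varphi(x)-x\|<\kappa$ for all $x\in\Omega$. It does not depend on the faithful representation, and it is finite when $D$ is exact. The \emph{Voiculescu--Brown entropy} of an automorphism $\beta$ (\cite{Voi,Brown}) is
\[
\hht(\beta)=\sup_{\Omega,\kappa}\ \limsup_{n\to\infty}\frac1n\log\rcp\bigl(\Omega\cup\beta(\Omega)\cup\cdots\cup\beta^{n-1}(\Omega),\kappa\bigr).
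\]
For commutative algebras it is the usual topological entropy.

\section{An operator-valued restricted isometry estimate}
\label{sec:RIP}

This section leads up to Theorem \ref{Thm:core}, which involves no group action. For $W\in M_n$ and $J\subseteq\{1,\ldots,n\}$, let $W_J$ be the corresponding principal submatrix. We begin with the existence of scalar restricted isometries.

\begin{Lemma}\label{Lemma:RIP}
For $\delta,\eta\in(0,1)$ there are $\gamma>0$, $C\geq1$ and $n_0$ with the following property. For each $n\geq n_0$ there is a scalar $m\times n$ matrix $\Gamma$, with $m\leq\delta n$, such that $W=\Gamma^*\Gamma-1$ satisfies $\|W\|\leq C$, and $\|W_J\|\leq\eta$ whenever $|J|\leq\gamma n$.
\end{Lemma}
\begin{proof}
Let $m=\lfloor\delta n\rfloor$. By \cite[Theorem 5.2]{BDDW}, there is $c>0$, depending only on $\eta$, such that for large $m$ a normalized Gaussian $m\times n$ matrix satisfies $\|W_J\|\leq\eta$ for all $|J|\leq k$ with positive probability, provided that $k\log(n/k)\leq cm$. We may take $k=\lfloor\gamma n\rfloor$ for a small fixed $\gamma$ and all large $n$. Splitting the columns into $\lceil n/k\rceil$ groups of size at most $k$ gives $\|\Gamma\|^2\leq2\lceil n/k\rceil$, which is bounded independently of $n$.
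\end{proof}

If $r_1,\ldots,r_n$ are commuting projections and at most $\gamma n$ of them are nonzero at each point of the spectrum, then the matrix $[r_jW_{jk}r_k]$ has norm at most $\eta$. The next lemma is a substitute for this observation when the $r_j$ do not commute.

\begin{Lemma}\label{Lemma:moment}
Let $\eta,\gamma\in(0,1)$ and $C\geq1$. Let $W\in M_n$ be self-adjoint, with $\|W\|\leq C$, and with $\|W_J\|\leq\eta$ whenever $|J|\leq\gamma n$. Suppose that $\eps>0$ satisfies
\begin{equation}\label{eq:eps}
4C\sqrt\eps\leq\eta\quad\text{and}\quad C(4\sqrt\eps)^{\gamma/2}\leq\eta .
\end{equation}
For $j=1,\ldots,n$, let $r_j$ be a function from a finite probability space $Y_j$ to the positive contractions in $M_N$, with $\|\E r_j^2\|\leq\eps$. For $y\in Y=\prod_jY_j$, set $\rho(y)=\mathrm{diag}(r_1(y_1),\ldots,r_n(y_n))$. Then for some $y\in Y$,
\[
\|\rho(y)W\rho(y)\|\leq2\eta\,(nN)^{1/(2n)}.
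\]
\end{Lemma}
\begin{proof}
Let $\rho$ and $M=\rho W\rho$ act by pointwise multiplication on $L^2(Y)\otimes\C^n\otimes\C^N$. Let $\E_j$ be the projection which integrates out the $j$th variable. The Hoeffding projections
\[
Q_J=\prod_{j\in J}(1-\E_j)\prod_{j\notin J}\E_j,\qquad J\subseteq\{1,\ldots,n\},
\]
are pairwise orthogonal, sum to $1$ and commute with $W$. Say that a vector has \emph{degree at most $k$} if it is in the range of $\sum_{|J|\leq k}Q_J$. Since $r_j$ commutes with $\E_i$ for $i\neq j$, the operator $\rho$ raises the degree by at most $1$.

Set $\Pi=\sum_j\E_j\otimes e_{jj}\otimes1$. Then $\|\Pi\rho^2\Pi\|\leq\max_j\|\E r_j^2\|\leq\eps$. Thus $\rho_0=(1-\Pi)\rho(1-\Pi)$ satisfies $\|\rho-\rho_0\|\leq2\sqrt\eps$. The $j$th diagonal entry of $\rho_0$ is $(1-\E_j)r_j(1-\E_j)$, so $\rho_0$ commutes with every $Q_J$. Moreover, on the range of $Q_J$ the projection $1-\Pi$ is the projection onto the coordinates $j\in J$.

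Put $M_0=\rho_0W\rho_0$ and $M_1=M-M_0$. We have shown the following.
\begin{itemize}
\item $M_0$ commutes with every $Q_J$, and $\|M_0Q_J\|\leq\|W_J\|$. Hence $\|M_0\|\leq C$, and $M_0$ has norm at most $\eta$ on the vectors of degree at most $\gamma n$.
\item $M_1$ raises the degree by at most $2$, and $\|M_1\|\leq4C\sqrt\eps\leq\eta$.
\end{itemize}

Let $\xi\in\C^n\otimes\C^N$ be a unit vector, viewed as a constant function, so that it has degree $0$. Expand $M^n\xi=(M_0+M_1)^n\xi$ as a sum of $2^n$ terms, and consider a term with $k$ factors equal to $M_1$. If $k\leq\gamma n/2$, the degree never exceeds $\gamma n$, so the term has norm at most $\eta^n$. If $k>\gamma n/2$, its norm is at most
\[
C^n(4\sqrt\eps)^k\leq C^n(4\sqrt\eps)^{\gamma n/2}\leq\eta^n .
\]
So $\|M^n\xi\|\leq(2\eta)^n$. Summing over an orthonormal basis of $\C^n\otimes\C^N$ gives
\[
\E\|M(y)\|^{2n}\leq\E\,\mathrm{Tr}\bigl(M(y)^{2n}\bigr)\leq nN(2\eta)^{2n},
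\]
and the lemma follows.
\end{proof}

By a \emph{random positive contraction} in a $C^*$-algebra we mean a function from a finite probability space to its positive contractions.

\begin{Thm}\label{Thm:core}
For $h>0$ and $\delta,t\in(0,1)$ there are $\eps,\kappa>0$ and $n_0$ with the following property. Let $n\geq n_0$, and let $e_1,\ldots,e_n$ be random positive contractions in a unital $C^*$-algebra $D$ with $\|\E e_j\|\leq\eps$. Let $\Omega$ consist of $1$ and all values of $e_j$ and $e_j^{1/2}$, for $j=1,\ldots,n$. If $\log\rcp(\Omega,\kappa)\leq hn$, then one can choose a value $\bar e_j$ of each $e_j$ so that
\begin{enumerate}
\item\label{core:small} $\sum_{j=1}^n[(\bar e_j-t)_+]\leq\delta n\,[1]$ in $\Cu(D)$;
\item\label{core:invertible} $\sum_{j=1}^n(1-\bar e_j)$ is invertible.
\end{enumerate}
\end{Thm}
\begin{proof}
Set $\eta=(t/8)\exp(-(h+1)/2)$. Take $\gamma<1$, $C$ and $n_0$ from Lemma \ref{Lemma:RIP}, and choose $\eps$ satisfying \eqref{eq:eps}. Choose $\kappa\leq1/2$ with $2C\sqrt{3\kappa}\leq t/4$.

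Let $\Gamma$ and $W$ be as in Lemma \ref{Lemma:RIP}, and let $\varphi\colon D\to M_N$ and $\psi\colon M_N\to B(H)$ realize $\rcp(\Omega,\kappa)$. Put $r_j=e_j^{1/2}$. The Schwarz inequality gives $\E\varphi(r_j)^2\leq\varphi(\E e_j)\leq\eps$. By Lemma \ref{Lemma:moment}, there are values $\bar r_j=\bar e_j^{1/2}$ such that $\rho'=\mathrm{diag}(\varphi(\bar r_j))$ satisfies
\[
\|\rho'W\rho'\|\leq2\eta\exp((h+1)/2)=t/4 .
\]

We transfer this bound to $\rho=\mathrm{diag}(\bar r_j)$. Write $\psi=V^*\pi(\cdot)V$, where $\pi$ is a unital representation of $M_N$ and $V$ is a contraction. Then $V^*V\geq\psi\varphi(1)\geq1/2$. For $r=\bar r_j$ and $X=\pi(\varphi(r))V-Vr$, we have
\[
X^*X\leq\psi\varphi(r^2)-\psi\varphi(r)r-r\psi\varphi(r)+r^2\leq3\kappa .
\]
Amplifying $\pi$ and $V$ to $n\times n$ matrices, we get $\|\pi(\rho')V-V\rho\|\leq\sqrt{3\kappa}$. The scalar matrix $W$ commutes with $V$, so
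\[
\|\pi(\rho'W\rho')V-V\rho W\rho\|\leq2C\sqrt{3\kappa}\leq t/4 .
\]
Therefore $\|\rho W\rho\|\leq\sqrt2\,(t/4+t/4)<t$.

It follows that $\rho^2-t\leq\rho\Gamma^*\Gamma\rho$. The right hand side is Cuntz equivalent to $\Gamma\rho^2\Gamma^*\in M_m(D)$, which proves (\ref{core:small}).

If (\ref{core:invertible}) fails, then some state vanishes on $\sum_j(1-\bar e_j)$. Its GNS vector $\xi$ satisfies $\bar r_j\xi=\xi$ for all $j$. As $m<n$, there is a unit vector $\lambda\in\ker\Gamma$. Then $\rho W\rho(\lambda\otimes\xi)=-\lambda\otimes\xi$, contradicting $\|\rho W\rho\|<1$.
\end{proof}

\section{Finite entropy and comparison along F{\o}lner sets}
\label{sec:entropy}

We now apply Theorem \ref{Thm:core} to the translates of a single random element. The argument needs the entropy bound only along some F{\o}lner sequence, and only up to inner automorphisms. We therefore use the following variant.

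\begin{Def}\label{Def:entropy}
Let $h(\alpha)\in[0,\infty]$ be the infimum of the numbers $h>0$ with the following property. For every finite $\Omega\subset A$ and $\kappa>0$ there are a F{\o}lner sequence $(F_n)$ and unitaries $w_{n,g}\in A$, for $g\in F_n$, such that
\[
\log\rcp\Bigl(\bigcup_{g\in F_n}\Ad(w_{n,g})\alpha_g^{-1}(\Omega),\kappa\Bigr)\leq h|F_n|\quad\text{for all }n .
\]
We say that $\alpha$ has \emph{locally finite entropy} if every finite subset of $A$ is approximately contained, to within any tolerance, in an invariant unital $C^*$-subalgebra $A_0$ with $h(\alpha|_{A_0})<\infty$.
\end{Def}

The number $h(\alpha)$ is an invariant of cocycle conjugacy. For a single automorphism, intervals show that $h(\alpha)\leq\hht(\alpha)$. If $\alpha^k$ is approximately inner for some $k>0$, then $h(\alpha)=0$, because the unitaries can be chosen to move every translate of $\Omega$ close to one of $\Omega,\alpha(\Omega),\ldots,\alpha^{k-1}(\Omega)$. Amplifying the approximations shows that the induced action on $M_L(A)$ has entropy at most $h(\alpha)$.

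The next proposition plays the role of the small boundary property. It says that an element which can be made small in each state separately can be made small in the Cuntz semigroup, on average along a F{\o}lner set.

\begin{Prop}\label{Prop:null}
Suppose that $h(\alpha)<\infty$. Let $(e_\lambda)$ be a bounded weakly null net in $M_L(A)_+$, and let $t,\delta>0$. Then for every sufficiently invariant $S$ there are indices $\lambda(g)$, for $g\in S$, such that
\[
\sum_{g\in S}\alpha_g^{-1}[(e_{\lambda(g)}-t)_+]\leq\delta|S|\,[1_A]\quad\text{in }\Cu(A).
\]
\end{Prop}
\begin{proof}
Replacing $A$ by $M_L(A)$ and $\delta$ by $\delta/L$, we may assume that $L=1$. We may also assume that the $e_\lambda$ are contractions and that $t,\delta<1$. Fix $h>h(\alpha)$, and take $\eps$, $\kappa$ and $n_0$ from Theorem \ref{Thm:core} for $2h$, $\delta/2$ and $t$.

By the Hahn--Banach theorem, some convex combination of the $e_\lambda$ has norm at most $\eps$. That is, there is a random positive contraction $e$, taking its values in the net, with $\|\E e\|\leq\eps$. Let $\Omega$ consist of $1$ and the values of $e$ and $e^{1/2}$. The number $h$ does not depend on $\Omega$, so Definition \ref{Def:entropy} provides $(F_n)$ and $w_{n,g}$ for $\Omega$, $\kappa$ and $h$. We may assume that $|F_n|\geq2n_0$ for all $n$.

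Let $\cT$ be given by the Ornstein--Weiss theorem for $(F_n)$ and $\delta/2$. Let $T\in\cT$, with $T\subseteq F_n$ and $|T|\geq|F_n|/2$. Theorem \ref{Thm:core} applies to the random elements $\Ad(w_{n,g})\alpha_g^{-1}(e)$, for $g\in T$. Inner automorphisms act trivially on $\Cu(A)$, so we obtain the required inequality for $T$, with $\delta/2$ in place of $\delta$. Applying $\alpha_s^{-1}$ gives the same for the translate $Ts$.

Now tile all but at most $\delta|S|/2$ points of $S$ by such translates. Each remaining point contributes at most $[1_A]$, whichever index is chosen for it.
\end{proof}

We use the following consequences of the comparison theorem and the type decomposition for projections in matrix algebras over a von Neumann algebra $\mathcal M$. Here $kP$ denotes the direct sum of $k$ copies of $P$.
\begin{enumerate}
\item[(V1)] If $kP\precsim kQ$ for some $k\geq1$, then $P\precsim Q$.
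\item[(V2)] If $P\precsim kQ_j$ for $j=1,\ldots,k$, then $P\precsim Q_1\oplus\cdots\oplus Q_k$.
\item[(V3)] For $P\in M_L(\mathcal M)$ and $N\geq1$, there is a homomorphism $\pi\colon M_N\to PM_L(\mathcal M)P$ with $P-\pi(1)\precsim N1_{\mathcal M}$.
\end{enumerate}
For (V2), cut by central projections on which one of the $Q_j$ is smallest. In (V3), one can take $\pi$ unital except on the finite type I part, where the remainder is a sum of fewer than $N$ abelian projections.

\begin{Cor}\label{Cor:mean}
Suppose that $h(\alpha)<\infty$. Let $p$ be a positive matrix over $A$, and let $t,\delta>0$.
\begin{enumerate}
\item\label{mean:comparison} Let $q$ be a positive matrix over $A$ with $k[p]\leq k[q]$ for some $k\geq1$. For every sufficiently invariant $S$ and every $C\subseteq S$,
\[
\sum_{g\in C}\alpha_g^{-1}[(p-t)_+]\leq\sum_{g\in C}\alpha_g^{-1}[q]+\delta|S|\,[1_A].
\]
\item\label{mean:division} Let $N\geq1$. For every sufficiently invariant $S$ there are positive matrices $p_g$ over $A$, for $g\in S$, such that $N[p_g]\leq[p]$, and for every $C\subseteq S$,
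\[
\sum_{g\in C}\alpha_g^{-1}[(p-t)_+]\leq N\sum_{g\in C}\alpha_g^{-1}[p_g]+\bigl(N|C|+\delta|S|\bigr)[1_A].
\]
\end{enumerate}
\end{Cor}
\begin{proof}
We work in $M_L(A)$ for a large $L$. Suppose that a positive element $a$ is the strong limit in $M_L(A^{**})$ of a bounded net $(a_\lambda)$ in $M_L(A)_+$. Then $e_\lambda=|a-a_\lambda|$ is weakly null, and $a-s\leq a_\lambda+(e_\lambda-s)_+$ for $s>0$. By Proposition \ref{Prop:null}, for sufficiently invariant $S$ there are indices $\lambda(g)$ such that, for all $C\subseteq S$,
\begin{equation}\label{eq:strong}
\sum_{g\in C}\alpha_g^{-1}[(a-s)_+]\leq\sum_{g\in C}\alpha_g^{-1}[a_{\lambda(g)}]+\delta|S|\,[1_A].
\end{equation}

For (\ref{mean:comparison}), let $a=(p-t/2)_+$, and let $P$ and $Q$ be the support projections of $a$ and $q$. There is a matrix $x$ over $A$ with $a\otimes1_k=x^*(q\otimes1_k)x$. Hence $kP\precsim kQ$, and by (V1) there is a partial isometry $v$ with $v^*Qv=P$. By the Kaplansky density theorem, $a$ is a strong limit of a bounded net of elements $a^{1/2}z^*q^{1/j}za^{1/2}$, with $z\in M_L(A)$ a contraction and $j\geq 1$. These are all Cuntz below $q$. Apply \eqref{eq:strong} with $s=t/2$.

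For (\ref{mean:division}), let $P$ be the support projection of $p$. Take $\pi$ from (V3), and write $P-\pi(1)=v^*v$, where $v$ is an $N\times L$ matrix over $A^{**}$. The corner $PM_L(A^{**})P$ is the bidual of the hereditary subalgebra $D$ generated by $p$. By \cite[Lemma 1.1]{HKW}, $\pi$ is a pointwise weak$^*$ limit of completely positive contractive order zero maps $\varphi\colon M_N\to D$. The positive contractions $\varphi(1)$ then converge strongly, because their weak$^*$ limit is a projection. So $p$ is a strong limit of a bounded net of elements
\[
p^{1/2}\bigl(\varphi(1)+z^*z\bigr)p^{1/2},
\]
with $z$ an $N\times L$ contraction over $A$. The class of such an element is at most $N[\varphi(e_{11})]+N[1_A]$, and $N[\varphi(e_{11})]=[\varphi(1)]\leq[p]$. Apply \eqref{eq:strong} with $a=p$ and $s=t$, and let $p_g$ be the element $\varphi(e_{11})$ with index $\lambda(g)$.
\end{proof}

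The error terms above are multiples of the unit. To absorb them, we need to know that the unit is dominated by distinct translates of any nonzero element. This does not follow from fullness alone, and we use the entropy bound a second time.

\begin{Lemma}\label{Lemma:full}
Suppose that $A$ is $\alpha$-simple and that $\alpha$ has locally finite entropy. For every nonzero $c\in A_+$ there is a finite set $K\subset G$ such that $[1]\leq\sum_{k\in K}\alpha_k^{-1}[c]$ in $\Cu(A)$.
\end{Lemma}
\begin{proof}
By $\alpha$-simplicity, there are a finite set $K_0\subset G$ and elements $x_{k,i}\in A$ such that $\sum_{k\in K_0}\sum_{i=1}^Mx_{k,i}^*\alpha_k^{-1}(c)x_{k,i}$ is invertible. Invertibility survives small perturbations. So there are an invariant unital subalgebra $A_0$ with $h(\alpha|_{A_0})<\infty$ and a positive contraction $c_0\in A_0$, with $c_0\precsim c$ in $A$, such that
\[
[1]\leq M\sum_{k\in K_0}\alpha_k^{-1}[c_0]\quad\text{in }\Cu(A_0).
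\]
Let $K_1$ be a disjoint union of $M$ right translates of $K_0$, and set $q=\bigoplus_{k\in K_1}\alpha_k^{-1}(c_0)$. By (V2), the support projection of $q$ dominates $1$ over $A_0^{**}$. As in the previous proof, there is a weakly null net of positive contractions $e_\lambda=1-z^*q^{1/j}z\in A_0$, with $z$ a contractive column. They satisfy $1-e_\lambda\precsim q$.

Fix $h>h(\alpha|_{A_0})$, and take $\eps$, $\kappa$ and $n_0$ from Theorem \ref{Thm:core} for $h|K_1|^2$ and $\delta=t=1/2$. Choose $e$, $\Omega$, $(F_n)$ and $w_{n,g}$ as in the proof of Proposition \ref{Prop:null}, and fix $n$ with $|F_n|\geq n_0|K_1|^2$. Let $T\subseteq F_n$ be maximal such that the sets $K_1g$, for $g\in T$, are pairwise disjoint. Then $|T|\geq|F_n|/|K_1|^2$. By Theorem \ref{Thm:core}(\ref{core:invertible}), some sum $\sum_{g\in T}\Ad(w_{n,g})\alpha_g^{-1}(1-e_{\lambda(g)})$ is invertible. Therefore
\[
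[1]\leq\sum_{g\in T}\alpha_g^{-1}[q]=\sum_{k\in K_1T}\alpha_k^{-1}[c_0],
\]
and we take $K=K_1T$.
\end{proof}

\section{Towers and pureness of the crossed product}
\label{sec:towers}

We now prove the main theorem. The following definition combines the coloured towers of Rokhlin dimension with the small remainders allowed by tracial Rokhlin properties and by almost finiteness (\cite{Kerr}).

\begin{Def}\label{Def:towers}
A \emph{castle} is a finite family $(f_i,S_i)_{i\in I}$, where the $f_i\in A_\omega\cap A'$ are nonzero positive contractions and the \emph{shapes} $S_i\subset G$ are finite, such that the \emph{levels} $\alpha_g(f_i)$, for $i\in I$ and $g\in S_i$, are pairwise orthogonal.

We say that $\alpha$ has \emph{tracial tower dimension at most $d$} if the following holds for every finite $K\subset G$, every $\eta>0$ and every nonzero $c\in A_+$. There are castles $(f_i,S_i)_{i\in I_l}$, for $l=0,\ldots,d$, not all empty and with $(K,\eta)$-invariant shapes, such that the sum $\sigma$ of all their levels satisfies
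\[
[(1-\sigma)_+]\leq[c]+\sum_{l=0}^d\sum_{i\in I_l}\eta|S_i|\,[f_i]\quad\text{in }\Cu(B_\omega).
\]
\end{Def}

Different castles are not required to commute. For $f\in(A_\omega\cap A')_+$, the map $[p]\mapsto[fp]$ from classes of positive matrices over $A$ to $\Cu(B_\omega)$ is well defined, additive and order preserving. Two positive matrices over $B$ which are Cuntz subequivalent over $B_\omega$ are also Cuntz subequivalent over $B$. For a castle, and for $g\in S_i$ and $g'\in S_j$, orthogonality of the levels gives
\begin{equation}\label{eq:levels}
f_i^{1/2}u_g^*u_{g'}f_j^{1/2}=\begin{cases}f_i&\text{if }(i,g)=(j,g'),\\0&\text{otherwise.}\end{cases}
\end{equation}
The \emph{support} of a finite sum $\sum_ga_gu_g$ is the set of $g$ with $a_g\neq0$. The first lemma is a standard type of argument.

\begin{Lemma}\label{Lemma:simple}
Suppose that $A$ is $\alpha$-simple and has nonempty castles with arbitrarily invariant shapes. Then every nonzero $c\in B_+$ Cuntz dominates a nonzero element of $A_+$. In particular, $B$ is simple.
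\end{Lemma}
\begin{proof}
Assume that $\|E(c)\|=1$, and set $c_1=(E(c)-1/2)_+$. Choose a self-adjoint $b$, with support in a finite set $K\ni1$, such that $\|b-c\|<1/4$. Choose a finite set $K_1$ such that the elements $\alpha_k^{-1}(c_1)$, for $k\in K_1$, generate $A$ as an ideal. Take a member $(f,S)$ of a castle with $KK_1s\subseteq S$ for some $s$.

The set $\{a\in A:fa=0\}$ is a proper ideal. So $y=f\alpha_g^{-1}(c_1)$ is nonzero for some $g\in K_1s$. Put $v=u_gf^{1/2}$. By \eqref{eq:levels}, $v^*bv=f\alpha_g^{-1}(E(b))$, so
\[
f\bigl(\alpha_g^{-1}(E(c))-1/2\bigr)\leq v^*bv-f/4\leq v^*cv .
\]
Hence $y\precsim c$ in $B_\omega$. Lift $y$ to a sequence $(y_j)$ in $A_+$, and let $0<t<\|y\|$. For $\omega$-almost all $j$, the element $(y_j-t)_+$ is nonzero and Cuntz below $c$.
\end{proof}

Until the end of this section, we assume that $A$ is $\alpha$-simple, and that $\alpha$ has locally finite entropy and tracial tower dimension at most $d$. Then $B$ is simple, unital and infinite dimensional. By Glimm's halving lemma and Lemma \ref{Lemma:simple}, for every nonzero $w\in\Cu(B)$ and every $k$ there is a nonzero $c\in A_+$ with $k[c]\leq w$.

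\begin{Lemma}\label{Lemma:small}
For every nonzero $c\in A_+$ there is $\delta>0$ such that every castle $(f_i,S_i)_{i\in I}$ with sufficiently invariant shapes satisfies $\sum_i\delta|S_i|\,[f_i]\leq[c]$ in $\Cu(B_\omega)$.
\end{Lemma}
\begin{proof}
Take $K$ from Lemma \ref{Lemma:full} and set $\delta=1/(2|K|^2)$. A $(K,1/2)$-invariant set $S$ contains at least $\delta|S|$ disjoint right translates of $K$. So $\delta|S|\,[1]\leq\sum_{g\in S}\alpha_g^{-1}[c]$ in $\Cu(A)$. Let $V$ be the row with entries $u_gf_i^{1/2}$, for $i\in I$ and $g\in S_i$. By \eqref{eq:levels}, $V^*cV$ is diagonal with entries $f_i\alpha_g^{-1}(c)$. As $V^*cV\precsim c$, the lemma follows.
\end{proof}

The regular representation assigns to $x\in M_n(B)$ the matrix whose $(g,g')$ entry is $\alpha_g^{-1}(E(xu_{g'}u_g^*))\in M_n(A)$. For finite $T\subset G$, let $x_T$ be its compression to $T\times T$. The map $x\mapsto x_T$ is unital and completely positive, and $x_{Tg}=\alpha_g^{-1}(x_T)$ under the obvious identification of $Tg$ with $T$.

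The next two propositions use the same sequence of choices. Suppose that we are given a nonzero $w\in\Cu(B)$, integers $n,N\geq1$, and a finite set $K\subset G$ containing $1$. For finite $T\subset G$, write $T'=\{g\in T:Kg\subseteq T\}$ and $T''=(T')'$.
\begin{enumerate}
\item[(C1)] Choose a nonzero $c\in A_+$ with $(n+d+1)[c]\leq w$. Choose $\delta\in(0,1)$ such that Lemma \ref{Lemma:small} holds for $c$ with the constant $(2n+2)\delta$.
\item[(C2)] By the Ornstein--Weiss theorem, choose a finite family $\cT$ of sets $T\ni1$ with $|T|\geq N/\delta$, such that every sufficiently invariant $S$ contains disjoint translates $Tg$ for which the sets $T''g$ cover at least $(1-\delta)|S|$ points.
\item[(C3)] Choose castles as in Definition \ref{Def:towers} for $c$ and some $\eta\leq\delta$. Their shapes are to be invariant enough for Lemma \ref{Lemma:small}, for (C2), and for finitely many applications of Corollary \ref{Cor:mean} which depend on $\cT$. Tile each $S_i$ as in (C2) by translates $Tg$, with $T\in\cT$ and $g\in C_{i,T}\subseteq S_i$.
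\end{enumerate}
Below, $\sum_i$ runs over all $d+1$ castles. By (C1),
\begin{equation}\label{eq:budget}
n[c]+\sum_i(2n+2)\delta|S_i|\,[f_i]\leq w .
\end{equation}
For a family $(p_T)_{T\in\cT}$ of positive matrices over $A$, set
\[
\Lambda_l(p_T)=\sum_{i\in I_l}\sum_{T\in\cT}\sum_{g\in C_{i,T}}[f_i\alpha_g^{-1}(p_T)]\in\Cu(B_\omega).
\]

\begin{Lemma}\label{Lemma:transfer}
Let $a\in M_n(B)_+$ have support in $K$, and let $s>0$. Then for each $l$,
\begin{equation}\label{eq:lower}
\Lambda_l\bigl((a_{T'}-s)_+\bigr)\leq[(a-s)_+]\quad\text{and}\quad\Lambda_l\bigl((a_{T''}-s)_+\bigr)\leq[(a-s)_+].
\end{equation}
Moreover,
\begin{equation}\label{eq:upper}
[(a-(d+1)s)_+]\leq\sum_{l=0}^d\Lambda_l\bigl((a_{T''}-s)_+\bigr)+n[c]+\sum_i2n\delta|S_i|\,[f_i].
\end{equation}
\end{Lemma}
\begin{proof}
Let $V_l$ be the row with entries $1_n\otimes u_kf_i^{1/2}$, where $i\in I_l$ and $k$ runs over the sets $T''g$ in the tiling of $S_i$. If $k\in T'g$, then $Kk\subseteq Tg$. So \eqref{eq:levels} gives
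\[
V_l^*aV_l=\bigoplus_{i,T,g}f_i\alpha_g^{-1}(a_{T''}),
\]
and likewise with $1$ in place of $a$. Thus
\[
\bigoplus_{i,T,g}f_i\alpha_g^{-1}(a_{T''}-s)=V_l^*(a-s)V_l\leq V_l^*(a-s)_+V_l .
\]
Taking the positive part of the left side proves the second inequality in \eqref{eq:lower}. The first is proved in the same way, using the sets $T'g$.

Let $r$ be the sum of $(1-\sigma)_+$ and of all levels which were not used in any $V_l$. Then $1\leq\sum_lV_lV_l^*+1_n\otimes r$. Every level $\alpha_k(f_i)$ is Cuntz equivalent to $f_i$, so $[r]\leq[c]+\sum_i2\delta|S_i|\,[f_i]$. We have
\[
a-(d+1)s\leq\sum_{l=0}^d\bigl(a^{1/2}V_lV_l^*a^{1/2}-s\bigr)_++a^{1/2}(1_n\otimes r)a^{1/2}.
\]
The $l$th summand is Cuntz equivalent to $(V_l^*aV_l-s)_+$. Finally, $(fp-s)_+\leq f(p-s)_+$ whenever $f$ is a positive contraction commuting with $p\geq0$. This proves \eqref{eq:upper}.
\end{proof}

\begin{Prop}\label{Prop:comparison}
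$B$ has $(d+1)$-comparison.
\end{Prop}
\begin{proof}
Suppose that $0\neq x<_sy_l$ for $l=0,\ldots,d+1$, and let $x'\ll x$. It suffices to show that $x'\leq\sum_ly_l$. Choose a positive matrix $\tilde a$ over $B$ and $s>0$ with $[\tilde a]\ll x$ and $x'\leq[(\tilde a-(3d+4)s)_+]$.

For $l\leq d$ there is $k_l\geq1$ with $k_l[\tilde a]\ll k_ly_l$. So there are positive matrices $\tilde b_l$ with $[\tilde b_l]\leq y_l$, and matrices $\tilde z_l$, such that
\[
\|\tilde a\otimes1_{k_l}-\tilde z_l^*(\tilde b_l\otimes1_{k_l})\tilde z_l\|<s .
\]
We may assume that $\tilde a$ and all $\tilde b_l$ lie in $M_n(B)$. Fix $s'>0$ with $s'\|\tilde z_l\|^2<s$ for all $l$.

Approximate these elements by $a\geq0$, $b_l\geq0$ and $z_l$, all supported in a finite set $K\ni1$ and with coefficients in one invariant unital subalgebra $A_0$ with $h(\alpha|_{A_0})<\infty$. We require that the last two strict inequalities still hold for the approximants, that $\|a-\tilde a\|<s$, and that $\|b_l-\tilde b_l\|<s'$. Then
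\[
x'\leq[(a-3(d+1)s)_+]\quad\text{and}\quad[(b_l-s')_+]\leq y_l .
\]
Carry out (C1) and (C2) with $w=y_{d+1}$, which is nonzero, and $N=1$.

For $T\in\cT$, let $Z$ be the $T'\times T''$ block of $z_l$ in the regular representation. Since $KT''\subseteq T'$, the compression of $z_l^*(b_l\otimes1)z_l$ to $T''$ is $Z^*((b_l)_{T'}\otimes1)Z$. Hence
\[
a_{T''}\otimes1_{k_l}-2s\leq Z^*\bigl(((b_l)_{T'}-s')_+\otimes1_{k_l}\bigr)Z .
\]
This gives $k_l[(a_{T''}-2s)_+]\leq k_l[((b_l)_{T'}-s')_+]$ in $\Cu(A_0)$. Apply Corollary \ref{Cor:mean}(\ref{mean:comparison}) in $A_0$ to each of these finitely many pairs, with $t=s$ and with $\delta/|\cT|$ in place of $\delta$. Then carry out (C3). Multiplying the resulting inequalities by $f_i$, summing, and using \eqref{eq:lower}, we get
\begin{align*}
\Lambda_l\bigl((a_{T''}-3s)_+\bigr)&\leq\Lambda_l\bigl(((b_l)_{T'}-s')_+\bigr)+\sum_{i\in I_l}\delta|S_i|\,[f_i]\\
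&\leq y_l+\sum_{i\in I_l}\delta|S_i|\,[f_i].
\end{align*}
By \eqref{eq:upper}, with $3s$ in place of $s$, and by \eqref{eq:budget}, we conclude that $x'\leq y_0+\cdots+y_d+w$.
\end{proof}

\begin{Prop}\label{Prop:division}
Let $x'\ll x$ in $\Cu(B)$, let $w\in\Cu(B)$ be nonzero, and let $N\geq1$. Then there are $y_0,\ldots,y_d\in\Cu(B)$ such that $Ny_l\leq x$ for each $l$, and $x'\leq N(y_0+\cdots+y_d)+w$.
\end{Prop}
\begin{proof}
We may assume that $w$ is the class of some $b\in B_+$. Approximating as in the previous proof, choose $s>0$ and $a\in M_n(B)_+$, with support in a finite set $K\ni 1$ and coefficients in an invariant unital subalgebra $A_0$ with $h(\alpha|_{A_0})<\infty$, such that
\[
x'\leq[(a-(2d+3)s)_+]\quad\text{and}\quad[(a-s)_+]\leq x .
\]
Carry out (C1) and (C2). For each $T\in\cT$, apply Corollary \ref{Cor:mean}(\ref{mean:division}) in $A_0$ to $p=(a_{T''}-s)_+$, with $t=s$ and with $\delta/|\cT|$ in place of $\delta$. Then carry out (C3). This produces matrices $p_{i,T,g}$, for $g\in C_{i,T}$. Let $v_l$ be the direct sum of the elements $f_i\alpha_g^{-1}(p_{i,T,g})$ with $i\in I_l$.

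By \eqref{eq:lower}, $N[v_l]\leq[(a-s)_+]$. Since the tiles have at least $N/\delta$ points, $N\sum_T|C_{i,T}|\leq\delta|S_i|$. Therefore
\[
\Lambda_l\bigl((a_{T''}-2s)_+\bigr)\leq N[v_l]+\sum_{i\in I_l}2\delta|S_i|\,[f_i].
\]
Put $a_1=(a-2(d+1)s)_+$. By \eqref{eq:upper} and \eqref{eq:budget}, $[a_1]\leq N\sum_l[v_l]+[b]$.

It remains to pass from $B_\omega$ to $B$. There are $s'>0$ and matrices $X$ and $X_l$ over $B_\omega$ such that
\[
\Bigl\|X^*\Bigl(b\oplus\bigoplus_l(v_l-s')_+\otimes1_N\Bigr)X-a_1\Bigr\|<s,\qquad\|X_l^*(a-s)_+X_l-v_l\otimes1_N\|<s' .
\]
These finitely many inequalities hold at some index $j$ of representing sequences, where the lifts $v_{l,j}$ of $v_l$ are chosen positive. Then $y_l=[(v_{l,j}-s')_+]$ satisfies $Ny_l\leq[(a-s)_+]\leq x$, and $x'\leq[(a_1-s)_+]\leq N\sum_ly_l+w$.
\end{proof}

The elements $y_l$ come from different castles. We combine them using Proposition \ref{Prop:comparison}.

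\begin{Lemma}\label{Lemma:divisible}
$B$ is $n$-almost divisible for some $n$ depending only on $d$.
\end{Lemma}
\begin{proof}
Put $m=d+1$. The algebra $B$ is exact, so its quasitraces are traces (\cite{Haa}). For $x\in\Cu(B)$, let $\hat x(\tau)=d_\tau(x)$ be its rank function on the space $T(B)$ of tracial states. We use the following standard fact about simple unital $C^*$-algebras (see \cite{Rordam92,Rordam04}): if $u'\ll u$, $v\neq0$ and $\hat u<\hat v$ everywhere, then $u'<_sv$.

Suppose first that $T(B)$ is empty. Given $v\neq0$, choose $v_0\neq0$ with $(m+1)v_0\leq v$. By the fact above and $m$-comparison, $u'\leq v$ whenever $u'\ll u$. So $\Cu(B)=\{0,\infty\}$, and the lemma holds. We now assume that $T(B)$ is nonempty. Nonzero elements then have strictly positive rank, and compactly contained elements have bounded rank.

\emph{Step 1. For $0\neq x'\ll x$ and $M\geq1$, there are $z\ll z_1\leq x$ with}
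\[
\hat x'\leq2M(d+1)\hat z\quad\textit{and}\quad M\hat z_1\leq(d+1)\hat x .
\]
Choose $x'\ll x''\ll x$ and $w\neq0$ with $2w\leq x'$. Proposition \ref{Prop:division} gives $y_l$ with $My_l\leq x$ and $x''\leq M\sum_ly_l+w$. Choose $y_l'\ll y_l''\ll y_l$ with $x'\leq M\sum_ly_l'+w$. Then $\hat x'\leq2M\sum_l\hat y_l'$.

Write $x=[a]$. There are positive elements $b_l$ in the hereditary subalgebra generated by $a$ with $y_l''\leq[b_l]\leq y_l$. Set $z_1=[b_0+\cdots+b_d]$. Then $y_l''\leq z_1\leq x$ and $z_1\leq\sum_ly_l$. Any $z\ll z_1$ which dominates all $y_l'$ is as required.

\emph{Step 2. Let $\theta=4(d+1)^2$. If $\phi$ is a strictly positive continuous function on $T(B)$ with $\phi<\hat x$, then there are $u$ and $v$ with $u+v\leq x$, $\phi<\theta\hat u$ and $\phi<\theta\hat v$.}

By compactness, there are $x'\ll x''\ll x$ with $\phi<\hat x'$. Apply Step 1 to $x'\ll x''$ with $M=2(d+1)$. Then $\phi<\theta\hat z$ and $\hat z_1\leq\hat x''/2$. By \cite[Lemma 7.1]{RW}, there is $v$ with $z+v\leq x''\leq z_1+v$. So $\hat v\geq\hat x''/2>\phi/2$, and we take $u=z$.

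\emph{Step 3.} Let $0\neq x'\ll x$ and $N\geq1$. Choose $x'\ll x_0\ll x_1\ll x_2\ll x_3\ll x$, and a continuous function $\phi$ with $\hat x_2\leq\phi\leq\hat x_3$. Starting from $\phi/2<\hat x_3$ and applying Step 2 $m$ times, we find $u_0,\ldots,u_m$ with $\sum_ju_j\leq x_3$ and $\hat x_2<2\theta^m\hat u_j$ for all $j$.

Apply Step 1 to $x_1\ll x_2$ with $M=2(d+1)\theta^mN$. Then $N\hat z_1<\hat u_j$, so $Nz<_su_j$ for all $j$. By $m$-comparison, $Nz\leq x_3\ll x$. Also $\hat x_1<3M(d+1)\hat z$, so $m$-comparison gives
\[
x'\ll x_0\leq3(m+1)M(d+1)z .
\]
The last coefficient is $N$ times a constant depending only on $d$.
\end{proof}

\begin{Thm}\label{Thm:main}
Let $\alpha$ be an action of a countably infinite amenable group $G$ on a unital separable exact $C^*$-algebra $A$, such that $A$ is $\alpha$-simple. Suppose that $\alpha$ has locally finite entropy and finite tracial tower dimension. Then $A\rtimes_\alpha G$ is simple and pure. If $A$ is nuclear, then $A\rtimes_\alpha G$ is $\Zh$-stable.
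\end{Thm}
\begin{proof}
The crossed product is simple by Lemma \ref{Lemma:simple}. It is pure by Proposition \ref{Prop:comparison}, Lemma \ref{Lemma:divisible} and \cite{APTV}. If $A$ is nuclear, then so is the crossed product, and it is $\Zh$-stable by \cite{EHSSTW} or \cite{OAI-TW}.
\end{proof}

\section{Rokhlin-type properties and examples}
\label{sec:examples}

We first check that Definition \ref{Def:towers} covers the usual sources of towers.

\begin{Prop}\label{Prop:sources}
The action $\alpha$ has finite tracial tower dimension in each of the following cases.
\begin{enumerate}
\item\label{src:Rok} $G$ is residually finite and $\alpha$ has finite Rokhlin dimension in the sense of \cite{SWZ}, not necessarily with commuting towers.
\item\label{src:tracial} $G=\Z$, $A$ is simple, and $\alpha$ has the generalized tracial Rokhlin property of \cite[Definition 6.1]{HO}.
\item\label{src:central} $G$ is abelian, and the center of $A$ contains an invariant unital copy of $C(X)$ such that the action on $X$ is free and minimal.
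\end{enumerate}
\end{Prop}
\begin{proof}
(\ref{src:Rok}) Let $d$ be the Rokhlin dimension. By \cite{Weiss}, $G$ has finite index normal subgroups $H$ with arbitrarily invariant transversals $S$. There are equivariant completely positive contractive order zero maps $\varphi_0,\ldots,\varphi_d\colon C(G/H)\to A_\omega\cap A'$ with $\sum_l\varphi_l(1)=1$. Each nonzero $\varphi_l(1_H)$ gives a castle with the single shape $S$, and $\sigma=1$.

(\ref{src:tracial}) Let $0<s<\|c\|$ and $k\geq1$. The definition provides approximately central, approximately equivariant towers of $k$ orthogonal positive elements of norm $1$, with remainder Cuntz below $(c-s)_+$. A sequence of such towers defines a castle in $A_\omega\cap A'$ with shape $\{0,\ldots,k-1\}$. By \cite[Lemma 2.7]{AGP}, the subequivalences of the remainders to $c$ can be approximately implemented by elements of norm at most $s^{-1/2}$. Hence $1-\sigma\precsim c$ in $A_\omega$.

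(\ref{src:central}) By \cite[Corollary E and Section 3.2]{Nar}, there are disjoint open towers $S_iV_i\subseteq X$ with $(K,\eta)$-invariant shapes whose complement is dynamically subequivalent to $\sum_i\lfloor\eta|S_i|\rfloor[V_i]$. This subequivalence holds for an open neighborhood $U$ of the complement. Choose positive contractions $f_i\in C(X)$, with open support $V_i$, such that $\sigma=1$ outside $U$. Dynamical subequivalence implies Cuntz subequivalence (\cite[Lemma 12.3]{Kerr}), so $[1-\sigma]\leq\sum_i\eta|S_i|\,[f_i]$.
\end{proof}

For a single automorphism, Theorem \ref{Thm:main} now takes the following form.

\begin{Cor}\label{Cor:Z}
Let $\alpha$ be an automorphism of a unital separable exact $C^*$-algebra $A$, with $\hht(\alpha)<\infty$. Suppose either that $A$ is $\alpha$-simple and $\alpha$ has finite Rokhlin dimension, or that $A$ is simple and $\alpha$ has the generalized tracial Rokhlin property. Then $A\rtimes_\alpha\Z$ is pure. If $A$ is nuclear, then $A\rtimes_\alpha\Z$ is $\Zh$-stable.
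\end{Cor}

\begin{Cor}\label{Cor:CXD}
Let $\gamma$ be the automorphism of $C(X)$ given by a minimal homeomorphism of mean dimension zero of an infinite compact metrizable space. Let $D$ be a simple unital separable exact $C^*$-algebra, and let $\beta\in\aut(D)$ satisfy $h(\beta)<\infty$. Then $(C(X)\otimes D)\rtimes_{\gamma\otimes\beta}\Z$ is pure, and it is $\Zh$-stable if $D$ is nuclear.
\end{Cor}
\begin{proof}
The algebra $C(X)\otimes D$ has no nontrivial invariant ideals, and Proposition \ref{Prop:sources}(\ref{src:central}) applies. By \cite[Section 6]{Lin}, $X$ is an inverse limit of factors $X_k$ of finite topological entropy $h_k$. Partitions of unity give approximations for $C(X_k)$ with exponential growth rate at most $h_k$ along every F{\o}lner sequence. Tensoring them with the approximations for $D$ shows that the entropy on $C(X_k)\otimes D$ is at most $h_k+h(\beta)$. So $\gamma\otimes\beta$ has locally finite entropy.
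\end{proof}

The case $D=\C$ is the theorem of Elliott and Niu (\cite{EN}). In general $D$ may have infinite radius of comparison, or may contain both finite and infinite projections. The hypothesis on $\beta$ holds if $\hht(\beta)<\infty$, and also if some nonzero power of $\beta$ is approximately inner.

We close by examining the hypotheses of Theorem \ref{Thm:main}.

\begin{Rmk}
The entropy hypothesis cannot be dropped, as the examples of \cite{GK} show. For minimal homeomorphisms of infinite spaces it is necessary as well as sufficient, by \cite{OAI-rc} and \cite{Lin}.
\end{Rmk}

\begin{Rmk}
The tower hypothesis is necessary whenever the action has towers in the tracial sense. Suppose that $A$ is $\alpha$-simple and has an invariant tracial state. Suppose also that there are castles with arbitrarily invariant shapes for which $1-\sigma$ is null in $2$-norm, uniformly over the invariant tracial states. This is implied by the weak Rokhlin property of \cite{ELNW}. If $B$ is pure, then $\alpha$ has tracial tower dimension zero.

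To see this, replace each $f_i$ by $\min(2f_i,1)$. The new remainder lifts to a sequence $(r_j)$ in $A_+$ with $\sup_{\tau\in T(B)}d_\tau(r_j)\to0$ along $\omega$. The algebra $B$ is simple by Lemma \ref{Lemma:simple}. So for $0<s<\|c\|$, strict comparison gives $r_j\precsim(c-s)_+$ for $\omega$-almost all $j$. We conclude as in Proposition \ref{Prop:sources}(\ref{src:tracial}).
\end{Rmk}

\begin{Exl}
Nuclearity is needed for $\Zh$-stability. Take an odometer on $X$, and let $\beta$ be the free shift on $D=C^*_r(\mathbb F_\infty)$, which has entropy zero (\cite{Dyk}). The crossed product in Corollary \ref{Cor:CXD} is $C(X)\rtimes_r\mathbb F_2$, where $\mathbb F_2=\mathbb F_\infty\rtimes\Z$ acts through $\Z$, and it is pure. Since $\mathbb F_2$ is not inner amenable, the central sequences of the factor $L^\infty(X)\rtimes\mathbb F_2$ lie asymptotically in $L^\infty(X)$ (\cite{Choda}). So this factor is not McDuff, and the crossed product is not $\Zh$-stable.
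\end{Exl}

Theorem \ref{Thm:main} does not contain the result of \cite[Section 4]{Hir}, which requires neither simplicity nor exactness. It also does not settle the commutative case for all amenable groups, because there the existence of towers is itself an open problem (see \cite{Nar}).

\begin{Question}
Does every free minimal action of a countably infinite amenable group on a compact metrizable space, with finite topological entropy, have finite tracial tower dimension?
\end{Question}

\begin{thebibliography}{99}

\bibitem{AW} R.~Ahlswede and A.~Winter. Strong converse for identification via quantum channels. \emph{IEEE Trans. Inform. Theory}, 48, 2002.

\bibitem{APTV} R.~Antoine, F.~Perera, H.~Thiel, and E.~Vilalta. Pure $C^*$-algebras. Preprint, arXiv:2406.11052, 2024.

\bibitem{ABP} D.~Archey, J.~Buck, and N.~C. Phillips. The structure of crossed products by automorphisms of $C(X,D)$. Preprint, 2020.

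\bibitem{AGP} M.~A. Asadi-Vasfi, N.~Golestani, and N.~C. Phillips. The Cuntz semigroup and the radius of comparison of the crossed product by a finite group. Preprint, arXiv:1908.06343, 2019.

\bibitem{BDDW} R.~Baraniuk, M.~Davenport, R.~DeVore, and M.~Wakin. A simple proof of the restricted isometry property for random matrices. \emph{Constr. Approx.}, 28, 2008.

\bibitem{Brown} N.~P. Brown. Topological entropy in exact $C^*$-algebras. \emph{Math. Ann.}, 314, 1999.

\bibitem{CT} E.~J. Cand\`es and T.~Tao. Decoding by linear programming. \emph{IEEE Trans. Inform. Theory}, 51, 2005.

\bibitem{Choda} M.~Choda. Inner amenability and fullness. \emph{Proc. Amer. Math. Soc.}, 86, 1982.

\bibitem{Dyk} K.~J. Dykema. Topological entropy of some automorphisms of reduced amalgamated free product $C^*$-algebras. \emph{Ergodic Theory Dynam. Systems}, 21, 2001.

\bibitem{ELNW} G.~A. Elliott, C.~G. Li, Z.~Niu, and Q.~Wang. Weak tracial approximation and a weak Rokhlin property for $C^*$-dynamical systems. Preprint, arXiv:2610.37558, 2026.

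\bibitem{EN} G.~A. Elliott and Z.~Niu. The $C^*$-algebra of a minimal homeomorphism of zero mean dimension. \emph{Duke Math. J.}, 166, 2017.

\bibitem{EHSSTW} S.~Evington, S.~Hua, C.~Schafhauser, A.~Seth, A.~Tikuisis, and S.~White. Regular simple nuclear $C^*$-algebras. Preprint, arXiv:2610.09390, 2026.

\bibitem{GK} J.~Giol and D.~Kerr. Subshifts and perforation. \emph{J. Reine Angew. Math.}, 639, 2010.

\bibitem{GL} E.~Glasner and C.~Liu. Comparison and almost finiteness for actions of amenable groups. Preprint, arXiv:2609.23702, 2026.

\bibitem{Haa} U.~Haagerup. Quasitraces on exact $C^*$-algebras are traces. \emph{C. R. Math. Acad. Sci. Soc. R. Can.}, 36, 2014.

\bibitem{HT} U.~Haagerup and S.~Thorbj{\o}rnsen. Random matrices and $K$-theory for exact $C^*$-algebras. \emph{Doc. Math.}, 4, 1999.

\bibitem{Hir} I.~Hirshberg. Rokhlin-type properties, approximate innerness and $\Zh$-stability. Preprint, 2020.

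\bibitem{HKW} I.~Hirshberg, E.~Kirchberg, and S.~White. Decomposable approximations of nuclear $C^*$-algebras. \emph{Adv. Math.}, 230, 2012.

\bibitem{HO} I.~Hirshberg and J.~Orovitz. Tracially $\Zh$-absorbing $C^*$-algebras. \emph{J. Funct. Anal.}, 265, 2013.

\bibitem{HWZ} I.~Hirshberg, W.~Winter, and J.~Zacharias. Rokhlin dimension and $C^*$-dynamics. \emph{Comm. Math. Phys.}, 335, 2015.

\bibitem{Kerr} D.~Kerr. Dimension, comparison, and almost finiteness. \emph{J. Eur. Math. Soc.}, 22, 2020.

\bibitem{Lin} E.~Lindenstrauss. Mean dimension, small entropy factors and an embedding theorem. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.}, 89, 1999.

\bibitem{Nar} P.~Naryshkin. URP, comparison, mean dimension, and sharp shift embeddability. Preprint, arXiv:2410.01757, 2024.

\bibitem{Niu} Z.~Niu. Comparison radius and mean topological dimension: Rokhlin property, comparison of open sets, and subhomogeneous $C^*$-algebras. Preprint, arXiv:1906.09172, 2019.

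\bibitem{OAI-TW} OpenAI. Cuntz comparison and Jiang--Su absorption. Preprint, github.com/openai/math, 2026.

\bibitem{OAI-rc} OpenAI. Radius of comparison equals half the mean dimension. Preprint, github.com/openai/math, 2026.

\bibitem{OW} D.~S. Ornstein and B.~Weiss. Entropy and isomorphism theorems for actions of amenable groups. \emph{J. Analyse Math.}, 48, 1987.

\bibitem{Rordam92} M.~R{\o}rdam. On the structure of simple $C^*$-algebras tensored with a UHF-algebra, II. \emph{J. Funct. Anal.}, 107, 1992.

\bibitem{Rordam04} M.~R{\o}rdam. The stable and the real rank of $\Zh$-absorbing $C^*$-algebras. \emph{Internat. J. Math.}, 15, 2004.

\bibitem{RW} M.~R{\o}rdam and W.~Winter. The Jiang--Su algebra revisited. \emph{J. Reine Angew. Math.}, 642, 2010.

\bibitem{SWZ} G.~Szab\'o, J.~Wu, and J.~Zacharias. Rokhlin dimension for actions of residually finite groups. \emph{Ergodic Theory Dynam. Systems}, 39, 2019.

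\bibitem{TW} A.~S. Toms and W.~Winter. Minimal dynamics and $K$-theoretic rigidity: Elliott's conjecture. \emph{Geom. Funct. Anal.}, 23, 2013.

\bibitem{Voi} D.~Voiculescu. Dynamical approximation entropies and topological entropy in operator algebras. \emph{Comm. Math. Phys.}, 170, 1995.

\bibitem{Weiss} B.~Weiss. Monotileable amenable groups. In \emph{Topology, ergodic theory, real algebraic geometry}, Amer. Math. Soc. Transl. Ser. 2, volume 202, 2001.

\bibitem{Winter} W.~Winter. Nuclear dimension and $\Zh$-stability of pure $C^*$-algebras. \emph{Invent. Math.}, 187, 2012.

\end{thebibliography}

\end{document}
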